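\documentclass[oneside,english]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}

\title{An external field for the Brown measure, and the probability of an outlier for nonselfadjoint random matrix polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 46L54. Secondary: 60B20, 60F10}
\keywords{Brown measure, $R$-diagonal operators, large deviations, spectral radius, spherical integrals}

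\begin{document}

\begin{abstract}
Suppose that $X_N$ is an arbitrary $*$-polynomial in independent Haar unitary and GUE matrices and in strongly convergent deterministic matrices, and let $X$ be its free limit. Using a variational problem over matrices of fixed size, we construct a function $Q$ that equals $\tau(\log|X-\lambda|^2)$ on the spectrum of $X$ and is strictly larger elsewhere. We prove that the difference is the exponential rate of the probability that $X_N$ has an eigenvalue near $\lambda$. This holds in the unbounded component of the resolvent set, and in the bounded components except possibly where the rate is locally constant and maximal. The upper large deviations of the spectral radius and of the rightmost eigenvalue follow. If $X_N$ has an independent Ginibre summand, the result holds in the entire plane. For the deformed single ring model it holds in the entire resolvent set, and $Q$ is given by a minimization in one real variable.
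\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mathcal A$ be a von Neumann algebra with a faithful normal tracial state $\tau$, and let $X\in\mathcal A$. The Brown measure \cite{Br} of $X$ is the probability measure $\mu_X$, carried by the spectrum $\sigma(X)$, for which
\[
\Phi(\lambda):=\tau(\log|X-\lambda|^2)=2\int_\CC\log|\lambda-z|\,d\mu_X(z),\quad\lambda\in\CC .
\]
Bercovici, Kitagawa, and Zhong \cite{BKZ} calculated $\Phi$ and $\mu_X$ when $X=X_1+X_2$, the summands are $*$-free, and $X_2$ is $R$-diagonal.

Such calculations are meant to describe eigenvalues of random matrices. Suppose that $p$ is a noncommutative $*$-polynomial and
\begin{equation}\label{eq:model}
X_N=p(A^{(N)},W_1,\dots,W_r).
\end{equation}
Here $A^{(N)}$ is a strongly convergent tuple of deterministic $N\times N$ matrices, and the $W_j$ are independent, each of them Haar unitary or GUE. This covers Ginibre matrices, sums $A+UBU^*$, and the deformed single ring model $A+U\Sigma V$. Let $X$ be the same polynomial in the limiting free variables. In many cases $\mu_X$ is known to be the limiting eigenvalue distribution \cite{GKZ,HZ,CKMYZ}. It does not tell us how likely it is that $X_N$ has an eigenvalue away from $\sigma(X)$, for instance an unstable eigenvalue when $X$ is stable. For polynomials in GUE matrices this probability is shown in \cite{CKMYZ} to be exponentially small. We wish to find the exponent.

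The answer is classical if the eigenvalues form a Coulomb gas in an external field $Q$. After $Q$ is normalized to equal $\Phi$ on the support of $\mu_X$, moving one eigenvalue to $\lambda$ costs $N(Q(\lambda)-\Phi(\lambda))$. For \eqref{eq:model} there is usually no formula for the joint law of the eigenvalues, and no field is given in advance. We show that there is one nevertheless.

\begin{thm}[Informal statement of Theorems \ref{thm:Q}, \ref{thm:eig}, and \ref{thm:ginibre}]
There is a function $Q$, obtained from a min--max problem over matrices whose size depends only on $p$, such that $Q=\Phi$ on $\sigma(X)$ and $Q>\Phi$ elsewhere. We have
\[
\PP(X_N\text{ has an eigenvalue near }\lambda)\approx e^{-N(Q(\lambda)-\Phi(\lambda))}
\]
throughout the unbounded component of $\CC\setminus\sigma(X)$. In a bounded component the same is true, except possibly at points near which $Q-\Phi$ is constant and maximal. If $X_N$ has an independent Ginibre summand, no point of $\CC$ is exceptional.
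\end{thm}

For the operators of \cite{BKZ} the field is explicit. Given a selfadjoint $h\in\mathcal A$ and $y\in\mathbb R$, set
\begin{equation}\label{eq:J}
J_h(y)=\sup\{\tau(\log(\alpha+\theta h))-\alpha-\theta y+1:\ \alpha,\theta\in\mathbb R,\ \alpha+\theta h>0\}.
\end{equation}

\begin{thm}[Informal statement of Proposition \ref{prop:ring} and Theorem \ref{thm:ring}]
For $X_N=A_N+U_N\Sigma_NV_N$, with limit $X_1+X_2$, we have
\[
Q(\lambda)=\inf_{y>0}\{J_{|X_1-\lambda|^2}(y)+J_{|X_2|^2}(y)+\log y\},\quad\lambda\in\CC,
\]
and no point of the resolvent set is exceptional.
\end{thm}

On the spectrum, this expression is the potential calculated in \cite{BKZ} from the Denjoy--Wolff point of a certain map. Off the spectrum, as long as the extrema are interior, it is the same formula evaluated at a real fixed point of that map (Remark \ref{rem:subordination}).

Much is known about large deviations of extreme eigenvalues of selfadjoint matrices. Guionnet and Ma\"ida \cite{GM20} treated $A+UBU^*$. Guionnet, Husson, and Reker \cite{GHR1,GHR2} treated Kronecker matrices and polynomials in Gaussian matrices. Austin \cite{Au} proved a large deviation principle for norms of polynomials in Haar unitaries. In the nonselfadjoint case, the results we know of concern Ginibre and elliptic matrices \cite{XZ,BLO} and matrices with independent subgaussian entries \cite{Han}. Bousseyroux and Potters \cite{BP} proposed using spherical integrals for nonnormal matrices. They conjectured, for Gibbs ensembles, that the field is the analytic continuation of $\Phi$ from inside the support. We prove the corresponding statement near regular boundary points of the deformed single ring model, and we give a deformed Ginibre model in which it fails farther away.

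Our method tilts the law of $X_N$ by a spherical integral, an idea of Guionnet and Husson \cite{GH}. We tilt by $\exp(-N\|Lv\|^2/\eps)$, where $L$ is a linearization of $X_N-\lambda$, and let $\eps\downarrow0$. For a matrix with a small singular value this integral sees only the determinant. Its expectation sees only a Gram matrix of bounded size. The resulting identity between a probability, a Gram matrix entropy, and a Fuglede--Kadison determinant is akin to the three-entropy formula of \cite{Au}, and our statement about singular values is close to \cite{Au,GHR2} when there are no deterministic matrices. A small singular value of a nonnormal matrix need not signal a nearby eigenvalue, so a further step is needed. Under the tilted law, $X_N$ is a bounded rank perturbation of a typical matrix, and its outliers are zeros of a perturbation determinant, as in \cite{Tao,Han}. In a bounded component that determinant may vanish identically in the limit; compare \cite{HYZ}. We exclude this by comparing the rates at two different points.

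We do not know whether the exception in the bounded components is ever needed. We also do not treat orthogonal ensembles, or the lower tail of the spectral radius.

Here is the plan of the paper. Section \ref{sec:integrals} compares spherical integrals with logarithmic integrals. We calculate $Q$ in Section \ref{sec:Q}, and we pass from singular values to eigenvalues in Section \ref{sec:eig}. Section \ref{sec:ring} treats sums with an $R$-diagonal term, and Section \ref{sec:examples} contains examples.

\section{Logarithmic integrals and spherical integrals}\label{sec:integrals}

We assume throughout that $A^{(N)}$ converges strongly to a tuple $a$ in $\mathcal A$. This means that the normalized trace and the norm of every $*$-polynomial in $A^{(N)}$ converge to those of the same polynomial in $a$. A GUE matrix has density proportional to $\exp(-N\Tr W^2/2)$. Let $w_j$ be a Haar unitary or a standard semicircular element, according to the type of $W_j$, with $a,w_1,\dots,w_r$ $*$-free. Put $X=p(a,w)$, $W=(W_1,\dots,W_r)$, and $\|W\|=\max_j\|W_j\|$. We use two known facts.
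\begin{enumerate}
\item[(F1)] $(A^{(N)},W)$ converges strongly to $(a,w)$ in probability, and this extends to matrices whose entries are polynomials \cite{Ma,CM}.
\item[(F2)] A function of $W$ that is $K$-Lipschitz for the Hilbert--Schmidt norm differs from its median by more than $\gamma$ with probability at most $C\exp(-cN\gamma^2/K^2)$. This follows from the logarithmic Sobolev inequalities for Gaussian and Haar measures \cite{MM}. In particular, $\PP(\|W\|>R)\le C\exp(-cNR^2)$ for $R\ge3$ and large $N$.
\end{enumerate}

A \emph{polynomial matrix} is a matrix of fixed $*$-polynomials. We denote its value at $(A^{(N)},W)$ by a letter such as $L_N$, and its value at $(a,w)$ by $\ell$. We write $\tau_d=\Tr\otimes\tau$ for the unnormalized trace on $M_d(\mathcal A)$, and $s(L)$ for the least singular value of $L$. The notation $h>0$ means that $h$ is positive and invertible. For $\ell\in M_d(\mathcal A)$, put
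\[
\Lambda_\ell(\kappa)=\tau_d(\log(\ell^*\ell+\kappa)),\quad\kappa\ge0 .
\]
Thus $\Lambda_\ell(\kappa)$ decreases to $\Lambda_\ell(0)\ge-\infty$ as $\kappa\downarrow0$. Large deviation principles have speed $N$, and we use the standard results in \cite{DZ}.

\begin{lem}\label{lem:concentration}
Let $L_N$ be a square polynomial matrix, and let $\kappa,\gamma>0$. Then
\[
\lim_{N\to\infty}\frac1N\log\PP\Big(\Big|\frac1N\log\det(L_N^*L_N+\kappa)-\Lambda_\ell(\kappa)\Big|>\gamma\Big)=-\infty .
\]
If $\ell$ is invertible, then $\PP(s(L_N)\le s(\ell)/2)\le e^{-cN}$ for some $c>0$ and large $N$. Otherwise, $s(L_N)\to0$ in probability.
\end{lem}

\begin{proof}
Fix $R\ge3$, and replace each GUE matrix by its nearest point in the ball $\{\|\cdot\|\le R\}$. This changes nothing when $\|W\|\le R$, and it makes $L_N$ a Lipschitz function of $W$ for the Hilbert--Schmidt norm, uniformly in $N$. The vector of singular values is a $1$-Lipschitz function of a matrix. Hence $s(L_N)$ has Lipschitz constant $O(1)$, and the normalized logarithmic determinant has Lipschitz constant $O(N^{-1/2})$. Their medians converge to $s(\ell)$ and $\Lambda_\ell(\kappa)$ by (F1). Now apply (F2), and let $R\to\infty$ for the first assertion. For the last one, recall that $s(\ell)>0$ is equivalent to invertibility in a finite algebra.
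\end{proof}

Given a $dN\times dN$ matrix $L$ and $\eps>0$, define
\[
S_\eps(L)=\Big(\frac e{d\eps}\Big)^{dN}\int e^{-N\|Lv\|^2/\eps}\,dv ,
\]
where $dv$ is the uniform probability measure on the unit sphere of $\CC^{dN}$.

\begin{lem}\label{lem:sandwich}
For every $\kappa>-s(L)^2$ we have
\[
\frac{e^{-Ns(L)^2/\eps}}{\det(L^*L+2d\eps)}\le S_\eps(L)\le\frac{e^{N\kappa/\eps}}{\det(L^*L+\kappa)} .
\]
\end{lem}

\begin{proof}
Put $n=dN$ and $M=L^*L$. Evaluating a Gaussian integral in polar coordinates gives
\[
\int\langle(M+\kappa)v,v\rangle^{-n}\,dv=\frac1{\det(M+\kappa)} .
\]
The upper bound follows from the inequality $x^de^{-x/\eps}\le(d\eps/e)^d$, applied to $x=\|Lv\|^2+\kappa$.

For the lower bound, write $M=s(L)^2\oplus M'$ and $v=(v_1,v')$ accordingly. The vector $v'$ is uniform in the unit ball of $\CC^{n-1}$, whose volume is $\pi^{n-1}/(n-1)!$, and
\[
\|Lv\|^2\le s(L)^2+\langle(M'+2d\eps)v',v'\rangle .
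\]
Under the Gaussian law with density proportional to $\exp(-N\langle(M'+2d\eps)v',v'\rangle/\eps)$, the mean of $\|v'\|^2$ is at most $1/2$. At least half of its mass therefore lies in the unit ball, and
\[
\int e^{-N\|Lv\|^2/\eps}\,dv\ge\frac{e^{-Ns(L)^2/\eps}\,(n-1)!\,(\eps/N)^{n-1}}{2\det(M'+2d\eps)} .
\]
To finish, use $(n-1)!\,(\eps/N)^{n-1}\ge(d\eps/e)^n/(d\eps)$ and $\det(M+2d\eps)\ge2d\eps\det(M'+2d\eps)$.
\end{proof}

We say that $L_N$ \emph{has rate} $i\in[0,+\infty]$ if both the lower and the upper limit, as $N\to\infty$, of $-\frac1N\log\PP(s(L_N)\le\delta)$ increase to $i$ as $\delta\downarrow0$.

\begin{prop}\label{prop:rate}
Let $L_N$ be a $d\times d$ polynomial matrix, and suppose that
\[
q_\eps=-\lim_{N\to\infty}\frac1N\log\EE S_\eps(L_N)
\]
exists for every $\eps>0$. Then $q=\lim_{\eps\downarrow0}q_\eps$ exists in $[-\infty,+\infty]$.
\begin{enumerate}
\item If $\ell$ is not invertible, then $q=\Lambda_\ell(0)$ and $L_N$ has rate $0$.
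\item If $\ell$ is invertible, then $L_N$ has rate $q-\Lambda_\ell(0)>0$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\Lambda=\Lambda_\ell$, and fix $\eps,\delta,\gamma>0$. Let $\mathcal E_N$ be the event that $\frac1N\log\det(L_N^*L_N+\kappa)$ is within $\gamma$ of $\Lambda(\kappa)$ for both $\kappa=\eps^2$ and $\kappa=2d\eps$. Lemma \ref{lem:sandwich}, with $\kappa=\eps^2$ and with $\kappa=-\delta^2/2$, gives
\begin{align}
-\tfrac1N\log S_\eps(L_N)&\le\delta^2/\eps+\Lambda(2d\eps)+\gamma&&\text{on }\mathcal E_N\cap\{s(L_N)\le\delta\},\label{eq:a}\\
-\tfrac1N\log S_\eps(L_N)&\ge\Lambda(\eps^2)-\eps-\gamma&&\text{on }\mathcal E_N,\label{eq:b}\\
-\tfrac1N\log S_\eps(L_N)&\ge\delta^2/(2\eps)+d\log(\delta^2/2)&&\text{on }\{s(L_N)>\delta\}.\label{eq:c}
\end{align}
We always have $S_\eps(L_N)\le e^{N\eps}\eps^{-2dN}$. By Lemma \ref{lem:concentration}, the complement of $\mathcal E_N$ is thus negligible at every exponential scale, both for $\PP$ and for $\EE S_\eps(L_N)$.

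Let $\underline i(\delta)\le\overline i(\delta)$ be the lower and upper limits of $-\frac1N\log\PP(s(L_N)\le\delta)$, and let $\underline i\le\overline i$ be their limits as $\delta\downarrow0$. Since $q_\eps$ is a true limit, we may evaluate it along any subsequence. From \eqref{eq:a}, letting $\gamma,\delta\downarrow0$, we get
\[
q_\eps\le\underline i+\Lambda(2d\eps).
\]
From \eqref{eq:b} and \eqref{eq:c} we get
\[
q_\eps\ge\min\{\overline i(\delta)+\Lambda(\eps^2)-\eps,\ \delta^2/(2\eps)+d\log(\delta^2/2)\}.
\]
If $\Lambda(0)>-\infty$, let $\eps\downarrow0$ and then $\delta\downarrow0$ to obtain
\[
\overline i+\Lambda(0)\le\liminf_{\eps\downarrow0}q_\eps\le\limsup_{\eps\downarrow0}q_\eps\le\underline i+\Lambda(0).
\]
By Lemma \ref{lem:concentration}, $\underline i>0$ if $\ell$ is invertible, and $\overline i=0$ otherwise. If $\Lambda(0)=-\infty$, then $\ell$ is not invertible, and the upper bound gives $q_\eps\to-\infty$.
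\end{proof}

We next need spherical integrals of higher rank with noncommuting coefficients. The scalar case of rank one is due to Guionnet and Ma\"ida \cite{GM05}. For a selfadjoint $h\in M_D(C^*(a))$, set
\[
\mathcal S(h)=\sup_K\{\tau_D(\log(K+h))-\Tr K\}+D ,
\]
where $K$ ranges over the Hermitian matrices in $M_D(\CC)$ with $K+h>0$. Let $\mathcal C$ consist of those $c>0$ in $M_D(\mathcal A)$ whose entries are $*$-polynomials in $a$ and which satisfy $(\mathrm{id}\otimes\tau)(c)=1$.

\begin{lem}\label{lem:duality}
We have $\mathcal S(h)=\inf_{c\in\mathcal C}\tau_D(hc-\log c)$. Consequently,
\[
J_h(y):=\sup_{\theta\in\mathbb R}\{\mathcal S(\theta h)-\theta y\}
\]
is the largest lower semicontinuous minorant of
\[
\psi_h(y)=\inf\{-\tau_D(\log c):c\in\mathcal C,\ \tau_D(hc)=y\}.
\]
\end{lem}

For $D=1$ this definition of $J_h$ agrees with \eqref{eq:J}.

\begin{proof}
Multiplicativity of the Fuglede--Kadison determinant, and $\log x\le x-1$, give
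\[
\tau_D(\log(K+h))+\tau_D(\log c)\le\tau_D((K+h)c)-D .
\]
Hence $\mathcal S(h)$ is at most the infimum.

For the converse, let $f(\Gamma)$ be the same infimum with the constraint replaced by $(\mathrm{id}\otimes\tau)(c)=\Gamma$. The function $f$ is finite and convex on the open cone $\{\Gamma>0\}$, so it has a subgradient $-K$ at $1$. Thus
\[
\tau_D((K+h)c-\log c)\ge f(1)+\Tr K
\]
for every polynomial $c>0$, and then by continuity for every $c>0$ in $M_D(C^*(a))$. Taking $c=1+t(K+h)_-$ with $t\to\infty$ shows that $K+h\ge0$, because $\tau$ is faithful. Taking $c=(K+h+\gamma)^{-1}$ then gives $f(1)\le\mathcal S(h)+D\gamma$ for every $\gamma>0$.

Finally, $\psi_h$ is convex and nonnegative, and $\inf_y\{\psi_h(y)+\theta y\}=\mathcal S(\theta h)$. The last assertion is therefore the Fenchel--Moreau theorem.
\end{proof}

For $y=(y_1,\dots,y_D)\in\CC^D\otimes\CC^N$, let $\Gamma(y)=[\langle y_\alpha,y_\beta\rangle]$ be the Gram matrix. Scalar matrices act on the first factor, so that
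\[
\Gamma(Ky)=K\Gamma(y)K^*,\qquad\langle Ky,y\rangle=\Tr(K\Gamma(y)).
\]
We call $\xi$ a \emph{frame} if $\Gamma(\xi)=1$. If the law of $y$ is invariant under the unitary group of $\CC^N$, then $y$ is distributed like $\Gamma(y)^{1/2}\xi$, where $\xi$ is a uniformly distributed frame independent of $\Gamma(y)$.

\begin{lem}\label{lem:frames}
Let $H_N$ be a selfadjoint $D\times D$ polynomial matrix in $A^{(N)}$, and let $\xi$ be a uniformly distributed frame. Then
\[
-\lim_{N\to\infty}\frac1N\log\EE e^{-N\langle H_N\xi,\xi\rangle}=\mathcal S(h),
\]
and $\langle H_N\xi,\xi\rangle$ satisfies the large deviation principle with rate function $J_h$.
\end{lem}

\begin{proof}
Let $g$ be a complex Gaussian vector with covariance $1/N$, and write $g=\Gamma(g)^{1/2}\xi$. If $K+h>0$, then $K+H_N>0$ for large $N$ by strong convergence, and
\[
\EE e^{-N\langle(K+H_N-1)g,g\rangle}=\frac1{\det(K+H_N)} .
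\]
The event $\|\Gamma(g)-1\|<\gamma$ is independent of $\xi$ and has probability tending to $1$. On it, the quadratic form above equals $\langle H_N\xi,\xi\rangle+\Tr K-D+O(\gamma)$. It follows that
\[
\liminf_{N\to\infty}-\tfrac1N\log\EE e^{-N\langle H_N\xi,\xi\rangle}\ge\mathcal S(h).
\]

Now fix $c\in\mathcal C$, and choose a selfadjoint polynomial matrix $C_N$ with limit $c$. For large $N$ we may change the covariance of $g$ to $C_N/N$. Under the new law, quadratic forms in $g$ with bounded coefficients have variance $O(1/N)$. Hence $\Gamma(g)\to1$ and $\langle H_N\xi,\xi\rangle\to\tau_D(hc)$ in probability. The normalized logarithm of the density of the new law with respect to the old one is
\[
\|g\|^2-\langle C_N^{-1}g,g\rangle-\tfrac1N\log\det C_N ,
\]
and it tends to $-\tau_D(\log c)$. Under the original law we therefore have, for every $\gamma>0$,
\[
\liminf_{N\to\infty}\tfrac1N\log\PP(|\langle H_N\xi,\xi\rangle-\tau_D(hc)|<\gamma)\ge\tau_D(\log c).
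\]
Together with Lemma \ref{lem:duality}, this proves the first assertion and the large deviation lower bound. The upper bound follows from Chebyshev's inequality and the first assertion, applied to $\theta H_N$.
\end{proof}

\section{The calculation of $Q$}\label{sec:Q}

We begin with the usual linearization, arranged so that no adjoint of a $w_j$ appears.

\begin{lem}\label{lem:lin}
There are $d\ge1$ and $d\times d$ polynomial matrices $b_0(\lambda),b_1,\dots,b_r$ in $a$ such that
\[
\ell(\lambda):=b_0(\lambda)+\sum_{j=1}^rb_j(1_d\otimes w_j)=e_1\,((X-\lambda)\oplus1_{d-1})\,e_2 .
\]
Here $e_1,e_2$ are polynomial matrices with polynomial inverses and Fuglede--Kadison determinant $1$. The same factorization holds for the matrices $L_N(\lambda)$ and $X_N$.
\end{lem}

\begin{proof}
Let $c_0$ be the constant term of $p$. For each other monomial $cx_m\cdots x_1$, introduce unknowns $u_1,\dots,u_m$ and the expressions $u_i-x_iu_{i-1}$, where $u_0$ is common to all monomials. If $x_i=w_j^*$ with $w_j$ unitary, use $w_ju_i-u_{i-1}$ instead. Place first the expression $(c_0-\lambda)u_0+\sum cu_m$, summed over the monomials. The matrix of these expressions has the required affine form, and it can be written as
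\[
\begin{pmatrix}c_0-\lambda&\beta\\\beta'&k\end{pmatrix}
=\begin{pmatrix}1&\beta\\0&k\end{pmatrix}
\begin{pmatrix}X-\lambda&0\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\k^{-1}\beta'&1\end{pmatrix},
\]
where $k$ is triangular and each of its diagonal entries is $1$ or a unitary $w_j$.
\end{proof}

Put $D=(r+1)d$, and let $b_\lambda=[b_0(\lambda),b_1,\dots,b_r]$, a $d\times D$ matrix. We write a matrix $\Gamma\in M_D(\CC)$ in $d\times d$ blocks $\Gamma_{ij}$, $0\le i,j\le r$, and we put $G=\Gamma_{00}$.

\begin{defn}\label{def:Q}
Let $\mathcal G$ be the set of those $\Gamma>0$ such that $\Tr G=1$, $\Gamma_{jj}=G$ if $W_j$ is Haar unitary, and $\Gamma_{0j}=\Gamma_{j0}$ if $W_j$ is GUE. For $\Gamma\in\mathcal G$, set
\[
\phi_j(\Gamma)=\log\det G+
\begin{cases}
d,&W_j\text{ Haar unitary},\\
\Tr(G^{-1}\Gamma_{jj})-\frac12\Tr((G^{-1}\Gamma_{0j})^2),&W_j\text{ GUE}.
\end{cases}
\]
For $\eps>0$, define
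\[
Q_\eps(\lambda)=d\log\eps+\inf_{\Gamma\in\mathcal G}\sup_K\Big\{\tau_D(\log(K+\eps^{-1}b_\lambda^*b_\lambda))-\Tr(K\Gamma)+\sum_{j=1}^r\phi_j(\Gamma)\Big\},
\]
where $K\in M_D(\CC)$ is Hermitian and $K+\eps^{-1}b_\lambda^*b_\lambda>0$.
\end{defn}

Let $v$ be uniform on the unit sphere of $\CC^d\otimes\CC^N$ and independent of $W$. Put
\[
y=(v,W_1v,\dots,W_rv)\in\CC^D\otimes\CC^N ,
\]
where $W_j$ acts on the second factor. Then $L_N(\lambda)v=B_\lambda y$, where $B_\lambda$ is the deterministic matrix that corresponds to $b_\lambda$.

\begin{lem}\label{lem:gram}
The matrix $\Gamma(y)$ satisfies the large deviation principle with the good rate function
\[
\mathcal J(\Gamma)=-\log\det\Gamma+\sum_{j=1}^r(\phi_j(\Gamma)-d)-d\log d,\quad\Gamma\in\mathcal G,
\]
extended by $+\infty$ outside $\mathcal G$.
\end{lem}

\begin{proof}
Write $v=G^{1/2}\xi$, where $\xi$ is a frame. The matrix $G$ has density proportional to $(\det G)^{N-d}$ on the positive matrices of trace one, so its rate function is $-\log\det G-d\log d$. We have
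\[
\Gamma(y)=(1\otimes G^{1/2})\,\Gamma'\,(1\otimes G^{1/2}),\qquad\Gamma'=\Gamma(\xi,W_1\xi,\dots,W_r\xi).
\]
The matrix $\Gamma'$ is independent of $G$, and we may calculate its law with $\xi$ fixed.

If $W_j$ is GUE, put $\eta_j=W_j\xi$. If $W_j$ is Haar unitary, realize $W_j\xi$ as $\Gamma(\eta_j)^{-1/2}\eta_j$, where $\eta_j$ is Gaussian with covariance $1/N$. In both cases $\eta_j=Z_j\xi+g_j$, where $g_j$ is a $d$-tuple of Gaussian vectors with covariance $1/N$ in the orthogonal complement of the components of $\xi$. The $d\times d$ matrix $Z_j$ has density proportional to $e^{-N\Tr Z^*Z}$ in the Haar case. In the GUE case it is Hermitian, with density proportional to $e^{-N\Tr Z^2/2}$. All the $Z_j$ and $g_j$ are independent.

The Wishart matrix $\Theta=\Gamma(g_1,\dots,g_r)$ has density proportional to $(\det\Theta)^{N-D}e^{-N\Tr\Theta}$, and hence rate function $\Tr\Theta-\log\det\Theta-rd$. The matrix $\Gamma''=\Gamma(\xi,\eta_1,\dots,\eta_r)$ determines $(Z,\Theta)$ and is determined by it, with
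\[
\det\Gamma''=\det\Theta,\qquad\Tr\Gamma''_{jj}=\Tr\Theta_{jj}+\Tr Z_j^*Z_j .
\]
The rate function of $\Gamma''$ is therefore
\[
-\log\det\Gamma''+\sum_{j=1}^r(\Tr\Gamma''_{jj}-d)-\frac12\sum_{W_j\text{ GUE}}\Tr Z_j^2 .
\]
We obtain $\Gamma'$ from $\Gamma''$ by normalizing the Haar blocks. For each such block this separates a term $\Tr\Gamma''_{jj}-d-\log\det\Gamma''_{jj}$, whose minimum is zero. By the contraction principle, $\Gamma'$ has rate function
\[
-\log\det\Gamma'+\sum_{W_j\text{ GUE}}\Big(\Tr\Gamma'_{jj}-d-\frac12\Tr Z_j^2\Big)
\]
on the set where the Haar blocks $\Gamma'_{jj}$ equal $1$ and the GUE blocks $Z_j=\Gamma'_{j0}$ are Hermitian. Add the rate function of $G$, and use $\det\Gamma=(\det G)^{r+1}\det\Gamma'$.
\end{proof}

\begin{prop}\label{prop:annealed}
We have $-\lim_{N\to\infty}\frac1N\log\EE S_\eps(L_N(\lambda))=Q_\eps(\lambda)$.
\end{prop}

\begin{proof}
The law of $y$ is unitarily invariant. Hence $\EE e^{-N\|B_\lambda y\|^2/\eps}=\EE e^{-NF_N(\Gamma(y))}$, where
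\[
F_N(\Gamma)=-\frac1N\log\EE e^{-N\|B_\lambda\Gamma^{1/2}\xi\|^2/\eps}
\]
and $\xi$ is a uniformly distributed frame in $\CC^D\otimes\CC^N$. The functions $F_N$ are nonnegative and equicontinuous on bounded sets of positive semidefinite matrices. By Lemma \ref{lem:frames}, they converge locally uniformly to
\[
F(\Gamma)=\mathcal S(\eps^{-1}\Gamma^{1/2}b_\lambda^*b_\lambda\Gamma^{1/2}).
\]
Varadhan's lemma now gives
\[
-\lim_{N\to\infty}\frac1N\log\EE S_\eps(L_N(\lambda))=d\log(d\eps/e)+\inf_{\mathcal G}(F+\mathcal J).
\]
For $\Gamma>0$, replacing $K$ by $\Gamma^{1/2}K\Gamma^{1/2}$ in the definition of $\mathcal S$ yields
\[
F(\Gamma)=\sup_K\{\tau_D(\log(K+\eps^{-1}b_\lambda^*b_\lambda))-\Tr(K\Gamma)\}+\log\det\Gamma+D .
\]
The terms $\log\det\Gamma$ and $d\log d$ cancel, and $D-rd-d=0$.
\end{proof}

This brings us to the main result of the section.

\begin{thm}\label{thm:Q}
The limit $Q(\lambda)=\lim_{\eps\downarrow0}Q_\eps(\lambda)$ exists for every $\lambda\in\CC$. We have $Q=\Phi$ on $\sigma(X)$ and $Q>\Phi$ elsewhere. Set $I=0$ on $\sigma(X)$ and $I=Q-\Phi$ elsewhere. Then $X_N-\lambda$ has rate $I(\lambda)$. The function $I$ is lower semicontinuous, and $I(\lambda)\to+\infty$ as $\lambda\to\infty$.
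\end{thm}

\begin{proof}
By Lemma \ref{lem:lin}, $\Lambda_{\ell(\lambda)}(0)=\Phi(\lambda)$, and $\ell(\lambda)$ is invertible precisely when $\lambda\notin\sigma(X)$. On the event $\|W\|\le R$, the numbers $s(L_N(\lambda))$ and $\min\{1,s(X_N-\lambda)\}$ are comparable, with constants that depend only on $R$. By (F2), the matrices $L_N(\lambda)$ and $X_N-\lambda$ have the same rate. Propositions \ref{prop:rate} and \ref{prop:annealed} give all the assertions except the last two. Lower semicontinuity holds because $s(X_N-\lambda)$ is $1$-Lipschitz in $\lambda$. The growth of $I$ follows from (F2) and the inequality $s(X_N-\lambda)\ge|\lambda|-\|X_N\|$.
\end{proof}

In particular, $Q$ does not depend on the linearization. The following corollary explains why we call $Q$ an external field.

\begin{cor}
Suppose that $\mu_X$ has finite logarithmic energy. Then $\mu_X$ is the unique minimizer of
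\[
\int Q\,d\nu-\iint\log|z-z'|\,d\nu(z)\,d\nu(z')
\]
among compactly supported probability measures $\nu$ of finite energy.
\end{cor}

\begin{proof}
We have $Q\ge\Phi$, with equality on the support of $\mu_X$. Hence the value at $\nu$ exceeds the value at $\mu_X$ by at least the logarithmic energy of $\nu-\mu_X$. This energy is positive unless $\nu=\mu_X$ \cite[Lemma I.1.8]{ST}.
\end{proof}

\section{Outlier eigenvalues of $X_N$}\label{sec:eig}

\subsection{Arbitrary polynomials}

We write $\DD(\lambda,\rho)$ for the open disk with center $\lambda$ and radius $\rho$.

\begin{defn}
A point $\lambda\notin\sigma(X)$ is a \emph{plateau point} if $I$ is finite and constant near $\lambda$, and this constant is the supremum of $I$ over the component of $\CC\setminus\sigma(X)$ that contains $\lambda$.
\end{defn}

Since $I$ tends to infinity, the unbounded component has no plateau points.

\begin{thm}\label{thm:eig}
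For every closed set $F\subset\CC$,
\[
\limsup_{N\to\infty}\frac1N\log\PP(\sigma(X_N)\cap F\ne\varnothing)\le-\inf_FI .
\]
If $\lambda\notin\sigma(X)$ is not a plateau point, then
\begin{equation}\label{eq:lower}
\liminf_{N\to\infty}\frac1N\log\PP(\sigma(X_N)\cap\DD(\lambda,\rho)\ne\varnothing)\ge-I(\lambda),\quad\rho>0 .
\end{equation}
\end{thm}

The proof uses the following coupling. We keep the notation $v,y$ of Section \ref{sec:Q}.

\begin{lem}\label{lem:coupling}
Let $\widetilde\PP$ be a law for $(v,W)$ whose density with respect to $\PP$ is a function of $y$. After enlarging the probability space, there is a tuple $W'$ whose law under $\widetilde\PP$ is the original law of $W$, and such that $\operatorname{rank}(W_j-W_j')\le2d$ for every $j$.
\end{lem}

\begin{proof}
The conditional law of $W$ given $y$ is the same under $\widetilde\PP$ and $\PP$, and the $W_j$ are conditionally independent. Let $V$ be the span of the $d$ components of $v$.

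If $W_j$ is GUE, its compression to $V^\perp$ keeps its Gaussian law after conditioning. Keep this block, and resample the other blocks.

If $W_j$ is Haar unitary, it is conditionally uniform among the unitaries with a given restriction to $V$. Choose a new uniformly distributed isometry from $V$ to $\CC^N$. Then choose a unitary $R_j$, depending only on the old and new isometries, that carries the first to the second and satisfies $\operatorname{rank}(R_j-1)\le2d$. The matrix $W_j'=R_jW_j$ is Haar distributed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eig}]
An eigenvalue in $\DD(\lambda,\delta)$ forces $s(X_N-\lambda)\le\delta$. The upper bound follows from Theorem \ref{thm:Q} by covering $F\cap\{|z|\le R\}$ with finitely many disks, and then letting $R\to\infty$ with the help of (F2).

For \eqref{eq:lower} we may assume that $I(\lambda)<+\infty$. We may also assume that the component of $\lambda$ contains a point $\lambda'$ with $I(\lambda')>I(\lambda)$. Indeed, if there is no such point, then $\lambda$ is a limit of points $\lambda_n$ with $I(\lambda_n)<I(\lambda)$, because it is not a plateau point. It is then enough to prove \eqref{eq:lower} at each $\lambda_n$, where we can take $\lambda'=\lambda$.

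Choose $\gamma_0,\delta'>0$ and $R\ge3$ such that, for large $N$,
\begin{equation}\label{eq:bad}
\PP(\|W\|>R\ \text{ or }\ s(X_N-\lambda')\le\delta')\le e^{-N(I(\lambda)+2\gamma_0)} .
\end{equation}
Choose a connected open set $\mathcal O$ that contains $\lambda$ and $\lambda'$ and whose closure is a compact subset of $\CC\setminus\sigma(X)$. We may assume that $\DD(\lambda,\rho)\subset\mathcal O$. The constants $C,c,k$ below do not depend on $N$ or on the parameters $\gamma,\delta,\eps$.

Fix $\gamma\in(0,\gamma_0)$ and $\delta>0$. Let $\widetilde\PP$ be the law of $(v,W)$ with density proportional to $e^{-N\|L_N(\lambda)v\|^2/\eps}$. The marginal density of $W$ is $S_\eps(L_N(\lambda))/\EE S_\eps(L_N(\lambda))$, and the denominator equals $e^{-N(Q_\eps(\lambda)+o(1))}$. As $\eps\downarrow0$, we have
\[
Q_\eps(\lambda)-\Lambda_{\ell(\lambda)}(\eps^2)+\eps\longrightarrow I(\lambda).
\]
By \eqref{eq:b} and \eqref{eq:c}, we can therefore fix $\eps$ so small that
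\begin{equation}\label{eq:tilt}
\widetilde\PP(E)\le e^{N(I(\lambda)+\gamma)}\PP(E)+o(1),\qquad\widetilde\PP(s(L_N(\lambda))>\delta)=o(1),
\end{equation}
uniformly over events $E$ that depend on $W$.

Let $W'$ be given by Lemma \ref{lem:coupling}, and put $X_N'=p(A^{(N)},W')$. The rank of $X_N-X_N'$ is at most a constant $k$. By (F1), \eqref{eq:bad}, and \eqref{eq:tilt}, the following hold with $\widetilde\PP$-probability tending to one:
\begin{gather*}
\|X_N\|+\|X_N'\|\le C,\qquad\sup_{z\in\mathcal O}\|(X_N'-z)^{-1}\|\le C,\\
s(X_N-\lambda)\le C\delta,\qquad s(X_N-\lambda')>\delta' .
\end{gather*}
On this event, consider the analytic function
\[
f(z)=\det T(z),\qquad T(z)=(X_N'-z)^{-1}(X_N-z),\quad z\in\mathcal O .
\]
The matrix $T(z)-1$ has rank at most $k$, so at most $2k$ singular values of $T(z)$ differ from $1$. All of them are bounded, and the least one is comparable to $s(X_N-z)$. With new constants $C,c>0$, we obtain
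\[
\sup_{\mathcal O}|f|\le C,\qquad|f(\lambda')|\ge c,\qquad|f(\lambda)|\le C\delta .
\]

If $\delta$ is small enough, every analytic function on $\mathcal O$ with these three properties has a zero in $\DD(\lambda,\rho)$. Otherwise, Montel's theorem would give a limit of functions without zeros in this disk that vanishes at $\lambda$ but not at $\lambda'$, contrary to Hurwitz's theorem. The zeros of $f$ are eigenvalues of $X_N$. Thus the event in \eqref{eq:lower} has $\widetilde\PP$-probability tending to one. By \eqref{eq:tilt}, its $\PP$-probability is eventually at least $\frac12e^{-N(I(\lambda)+\gamma)}$, and $\gamma$ is arbitrary.
\end{proof}

\begin{cor}\label{cor:radius}
Denote the spectral radius by $\operatorname{spr}$. For $x>\operatorname{spr}(X)$, we have
\[
\lim_{N\to\infty}\frac1N\log\PP(\operatorname{spr}(X_N)\ge x)=-\inf_{|\lambda|\ge x}I(\lambda)
\]
whenever the right-hand side is continuous at $x$, and hence for all but countably many such $x$. The same holds for the largest real part of an eigenvalue, with $\Re\lambda$ in place of $|\lambda|$ and $x>\max\Re\,\sigma(X)$.
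\end{cor}

\begin{proof}
The sets $\{|\lambda|\ge x\}$ and $\{\Re\lambda\ge x\}$ lie in the unbounded component of the resolvent set. Apply the upper bound to these sets, and \eqref{eq:lower} at their interior points.
\end{proof}

\subsection{Polynomials with a Ginibre summand}

Suppose now that
\[
X_N=Y_N+\sqrt t\,C_N,\quad t>0,
\]
where $Y_N$ is an arbitrary model of the form \eqref{eq:model}, with limit $Y$, and $C_N$ is an independent complex Ginibre matrix with entries of variance $1/N$. This is again of the form \eqref{eq:model}, since $C_N=(W+iW')/\sqrt2$ for two independent GUE matrices $W,W'$.

We need two known formulas. The first is Zhong's formula \cite{Zh} for a circular perturbation, which can be written as
\begin{equation}\label{eq:zhong}
\Phi(\lambda)=\sup_{\kappa>0}\{\Lambda_{Y-\lambda}(\kappa)-\kappa/t\}.
\end{equation}
The second comes from the partial Schur decomposition; see \cite{Fy} for the Jacobian. Given $Y_N$, the mean number of eigenvalues of $X_N$ per unit area at $z$ is
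\begin{equation}\label{eq:schur}
n(z)=\frac{(N/t)^N}{\pi(N-1)!}\int e^{-N\|(Y_N-z)v\|^2/t}\;\EE|\det(Y_N^v-z+\sqrt t\,C_N^v)|^2\,dv .
\end{equation}
The superscript $v$ denotes compression to $v^\perp$, and the expectation is over $C_N$.

\begin{thm}\label{thm:ginibre}
For $X_N=Y_N+\sqrt t\,C_N$, the bound \eqref{eq:lower} holds at every $\lambda\in\CC$.
\end{thm}

\begin{proof}
Assume that $I(\lambda)<+\infty$, and fix $\kappa>0$. For a matrix $B$ acting on $v^\perp$, expansion in minors gives
\[
\EE|\det(B+\sqrt t\,C_N^v)|^2=\int_0^\infty\det(B^*B+tu)\,Ne^{-Nu}\,du\ge e^{-N\kappa/t}\det(B^*B+\kappa).
\]
We take $B=Y_N^v-z$. Its extension by zero differs from $Y_N-z$ by a matrix of rank at most two. By interlacing and Stirling's formula, \eqref{eq:schur} implies
\begin{equation}\label{eq:n}
n(z)\ge e^{-N\kappa/t-o(N)}\,S_t(Y_N-z)\det(|Y_N-z|^2+\kappa),
\end{equation}
uniformly when $z$ and $\|Y_N\|$ are bounded.

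Fix $0<\eps<\min\{1,\rho\}$. Let $\mathcal F_N$ be the event that $\|Y_N\|\le R$ and
\[
\tfrac1N\log\det(|Y_N-\lambda|^2+\kappa)\ge\Lambda_{Y-\lambda}(\kappa)-\eps .
\]
By (F2) and Lemma \ref{lem:concentration}, we can choose $R$, independently of $\eps$, so that $\PP(\mathcal F_N^c)\le e^{-N(I(\lambda)+1)}$ for large $N$. On $\mathcal F_N$, for $|z-\lambda|<\eps$, the bound \eqref{eq:n} gives
\[
n(z)\ge e^{N(\Lambda_{Y-\lambda}(\kappa)-\kappa/t-C\eps-o(1))}\,S_{t+\eps}(Y_N-\lambda),
\]
where $C$ does not depend on $\eps$.

The vector $C_Nv$ is Gaussian with covariance $1/N$. A Gaussian integration therefore shows that
\begin{equation}\label{eq:heat}
\EE[S_\eps(X_N-\lambda)\mid Y_N]=S_{t+\eps}(Y_N-\lambda).
\end{equation}
Apply \eqref{eq:a} to $X_N-\lambda$, with $d=1$ and $\delta=\gamma=\eps$. Since $\PP(s(X_N-\lambda)\le\eps)\ge e^{-N(I(\lambda)+o(1))}$, we obtain
\[
\EE[1_{\mathcal F_N}S_{t+\eps}(Y_N-\lambda)]\ge e^{-N(I(\lambda)+\Lambda_{X-\lambda}(2\eps)+2\eps+o(1))} .
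\]
The probability of an eigenvalue in $\DD(\lambda,\eps)$ is at least $1/N$ times the mean number of such eigenvalues. Hence the lower limit in \eqref{eq:lower} is at least
\[
-I(\lambda)-\Lambda_{X-\lambda}(2\eps)+\Lambda_{Y-\lambda}(\kappa)-\kappa/t-(C+2)\eps .
\]
Let $\eps\downarrow0$, take the supremum over $\kappa$, and use \eqref{eq:zhong}.
\end{proof}

For these models, the points that eigenvalues approach at subexponential cost are thus exactly the points of $\sigma(X)$, whether or not they belong to the support of $\mu_X$.

\section{Sums with an $R$-diagonal term}\label{sec:ring}

In this section $X_N=A_N+U_N\Sigma_NV_N$, where $U_N,V_N$ are independent Haar unitary matrices and $(A_N,\Sigma_N)$ converges strongly. The limit is $X=X_1+X_2$, where $X_2$ is $R$-diagonal and $*$-free from $X_1$. We assume that $X_2\ne0$.

The following properties of \eqref{eq:J} are immediate from the definition. The function $J_h$ is convex, lower semicontinuous, and nonnegative, and it vanishes only at $\tau(h)$. It is infinite outside the convex hull of $\sigma(h)$. Inside this hull, optimizing over the common scale of $\alpha$ and $\theta$ gives
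\begin{equation}\label{eq:J2}
J_h(y)=\sup\{\tau(\log(1+\theta(h-y))):1+\theta(h-y)>0\}.
\end{equation}
If $h\ge0$ and $h\ne0$, then $J_h(0)=+\infty$. If $h>0$, the substitution $(\alpha,\theta)\mapsto(y\theta,y\alpha)$ gives
\begin{equation}\label{eq:inverse}
J_h(y)+\log y=\tau(\log h)+J_{h^{-1}}(1/y),\quad y>0 .
\end{equation}

\begin{prop}\label{prop:ring}
Suppose that $X_1\ne\lambda$, and put $J_1=J_{|X_1-\lambda|^2}$ and $J_2=J_{|X_2|^2}$. Then
\[
Q(\lambda)=\inf_{y>0}\{J_1(y)+J_2(y)+\log y\}.
\]
\end{prop}

\begin{proof}
We apply Proposition \ref{prop:rate} directly to $L_N=X_N-\lambda$, with $d=1$. By Theorem \ref{thm:Q}, the resulting number $q$ is $Q(\lambda)$.

For a uniform unit vector $v$, put $y_1=\|(A_N-\lambda)v\|^2$ and $y_2=\|\Sigma_NV_Nv\|^2$. Then $\|L_Nv\|^2$ has the law of $y_1+y_2+2\sqrt{y_1y_2}\,\Re\zeta$, where $y_1,y_2,\zeta$ are independent and $\zeta$ has density proportional to $(1-|\zeta|^2)^{N-2}$ in the unit disk. By Lemma \ref{lem:frames} and Varadhan's lemma,
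\[
q_\eps=\inf_{y_1,y_2\ge0}\{J_1(y_1)+J_2(y_2)+g_\eps(y_1,y_2)\},
\]
where
\[
g_\eps(y_1,y_2)=\inf_{0\le u<1}\Big\{\frac{y_1+y_2-2u\sqrt{y_1y_2}}\eps-\log(1-u^2)\Big\}+\log\eps-1 .
\]
The choice $u=1-\eps/(2y)$ shows that $\limsup_{\eps\downarrow0}g_\eps(y,y)\le\log y$. Hence $q$ is at most the stated infimum.

For the converse, put $y_*=\max\{y_1,y_2\}$. The numerator above is at least $(1-u^2)y_*$, and also at least $(\sqrt{y_1}-\sqrt{y_2})^2$. Therefore
\[
g_\eps\ge\log y_*,\qquad g_\eps\ge\eps^{-1}(\sqrt{y_1}-\sqrt{y_2})^2+\log\eps-1 .
\]
Suppose that $q<+\infty$, and choose near minimizers $(y_1,y_2)$ as $\eps\downarrow0$. They are positive and bounded. By the second inequality, they converge along a subsequence to a point $(y,y)$. If $y>0$, lower semicontinuity and the first inequality give $q\ge J_1(y)+J_2(y)+\log y$. If $y=0$, then $y_*$ is eventually smaller than the zeros of $J_1$ and $J_2$, so $J_i(y_i)\ge J_i(y_*)$ by convexity. The value at $(y_1,y_2)$ is then at least $J_1(y_*)+J_2(y_*)+\log y_*$. In both cases $q$ is at least the stated infimum.
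\end{proof}

Assume from now on that $X_1$ is not a scalar. As in \cite{BKZ}, write $m_p(T)=\tau(|T|^p)$ and
\begin{align*}
F_1&=\{\lambda:m_{-2}(X_1-\lambda)\,m_2(X_2)\le1\},\\
F_2&=\{\lambda:m_2(X_1-\lambda)\,m_{-2}(X_2)\le1\}.
\end{align*}
By \cite[Proposition 3.5, Theorems 3.7 and 3.13]{BKZ}, the complement of $F_1\cup F_2$ is contained in the support of $\mu_X$. Moreover, $\Phi(\lambda)=\tau(\log|X_1-\lambda|^2)$ on $F_1$, and $\Phi(\lambda)=\tau(\log|X_2|^2)$ on $F_2$.

We distinguish two situations.
\begin{enumerate}
\item[(a)] $X_1-\lambda$ is invertible. We put $R_\lambda=(X_1-\lambda)^{-1}$, $k=|X_2|^2$, and $\Phi_0(\lambda)=\tau(\log|X_1-\lambda|^2)$.
\item[(b)] $X_2$ is invertible. We put $R_\lambda=X_1-\lambda$, $k=|X_2|^{-2}$, and $\Phi_0(\lambda)=\tau(\log|X_2|^2)$.
\end{enumerate}
In either case, set $h_\lambda=R_\lambda^*R_\lambda$. Proposition \ref{prop:ring} and \eqref{eq:inverse} give
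\begin{equation}\label{eq:xy}
Q(\lambda)=\Phi_0(\lambda)+\min_{xy=1}\{J_{h_\lambda}(x)+J_k(y)\}.
\end{equation}

\begin{thm}\label{thm:ring}
We have $\lambda\notin\sigma(X)$ if and only if \emph{(a)} or \emph{(b)} holds with $\tau(h_\lambda)\tau(k)<1$. In that case,
\[
I(\lambda)=\min_{xy=1}\{J_{h_\lambda}(x)+J_k(y)\}.
\]
There are no plateau points, so \eqref{eq:lower} holds at every $\lambda\notin\sigma(X)$.
\end{thm}

\begin{proof}
If (a) or (b) holds with $\tau(h_\lambda)\tau(k)\le1$, then $\lambda\in F_1$ or $\lambda\in F_2$, respectively, and $\Phi(\lambda)=\Phi_0(\lambda)$. The minimum in \eqref{eq:xy} is positive exactly when this inequality is strict. By Theorem \ref{thm:Q}, this is exactly when $\lambda\notin\sigma(X)$.

Conversely, every $\lambda\notin\sigma(X)$ belongs to $F_1\cup F_2$. Suppose that $\lambda\in F_1$ and that $h=|X_1-\lambda|^2$ is not invertible. Then every admissible pair in \eqref{eq:J} has $\alpha>0$. For $y=m_2(X_2)$ we get
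\[
\tau(\log(y(\alpha+\theta h)h^{-1}))\le\alpha y\,\tau(h^{-1})+\theta y-1\le\alpha+\theta y-1 .
\]
Hence $J_h(y)+\log y\le\tau(\log h)$. Since $J_2(y)=0$, this gives $Q(\lambda)\le\Phi(\lambda)$, contrary to Theorem \ref{thm:Q}. Thus (a) holds. If $\lambda\in F_2$, the same argument with the summands interchanged shows that (b) holds.

To exclude plateau points, we show that $I$ has no finite local minimum outside $\sigma(X)$. Let $\lambda_0\notin\sigma(X)$ with $I(\lambda_0)<+\infty$, and let $(x,y)$ attain the minimum. By Lemma \ref{lem:duality} with $D=1$, there are $c_n\in\mathcal C$ such that
\[
\tau(h_{\lambda_0}c_n)\to x,\qquad-\tau(\log c_n)\to J_{h_{\lambda_0}}(x).
\]
Let $\varphi$ be a weak$^*$ limit point of the states $\tau(\,\cdot\,c_n)$ on $C^*(a)$. Then $\varphi(h_{\lambda_0})=x$. The same lemma and lower semicontinuity show that
\[
J_h(\varphi(h))\le J_{h_{\lambda_0}}(x)
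\]
for every selfadjoint $h\in C^*(a)$.

The function $\lambda\mapsto\varphi(R_\lambda^*R_\lambda)$ has Laplacian $4\varphi(R_\lambda'^{\,*}R_\lambda')$, which is positive because the derivative $R_\lambda'$ is invertible. It therefore has no local maximum. We can thus find $\lambda$ arbitrarily close to $\lambda_0$ such that $x'=\varphi(h_\lambda)$ satisfies
\[
x'y>1>\tau(h_\lambda)\tau(k).
\]
The open segment from $(x',y)$ to $(\tau(h_\lambda),\tau(k))$ contains a point whose coordinates have product $1$. The convex function $J_{h_\lambda}+J_k$ is at most $I(\lambda_0)$ at the first endpoint, and it vanishes at the second. Since $I(\lambda_0)>0$, we conclude that $I(\lambda)<I(\lambda_0)$.
\end{proof}

The next result is the analogue, for this model and near the boundary, of the conjecture in \cite{BP}.

\begin{prop}\label{prop:analytic}
Suppose that \emph{(a)} or \emph{(b)} holds at $\lambda_0$, that $\tau(h_{\lambda_0})\tau(k)=1$, and that $h_{\lambda_0}$ is not a scalar. Then $Q$ is real-analytic near $\lambda_0$. In particular, it continues $\Phi$ analytically across the boundary of $\sigma(X)$ there.
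\end{prop}

\begin{proof}
If $h$ is not a scalar and $y=\tau(h)$, the concave function of $\theta$ in \eqref{eq:J2} has a nondegenerate maximum at $\theta=0$. By the implicit function theorem, $J_{h_\lambda}(x)$ is real-analytic near $(\lambda_0,\tau(h_{\lambda_0}))$, with positive second derivative in $x$. If $k$ is a scalar, then $y=k$ in \eqref{eq:xy}, and we are done. Otherwise, $J_k$ has the same properties near $\tau(k)$. The minimum in \eqref{eq:xy} tends to zero as $\lambda\to\lambda_0$, so every minimizer $y$ tends to $\tau(k)$. There the function $J_{h_{\lambda_0}}(1/y)+J_k(y)$ has a nondegenerate minimum, and the implicit function theorem applies again.
\end{proof}

\begin{rem}\label{rem:subordination}
Let $G_1,G_2$ be the Cauchy transforms of the symmetrized laws of $|X_1-\lambda|$ and $|X_2|$, and put $H_j(\omega)=1/G_j(\omega)-\omega$. Suppose that the infimum in Proposition \ref{prop:ring} is attained at a critical point $y$, and that the two suprema \eqref{eq:J2} are attained at interior points $\theta_1,\theta_2\ne0$. Then $\theta_1+\theta_2=1/y$, so we can choose $\omega_1,\omega_2$ with
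\[
\omega_j^2=y-1/\theta_j,\qquad\omega_1\omega_2=-y .
\]
The equation for $\theta_j$ reads $G_j(\omega_j)=-\theta_j\omega_j$. It gives $H_1(\omega_1)=\omega_2$ and $H_2(\omega_2)=\omega_1$, and then
\[
Q(\lambda)=\tau\big(\log\big||X_1-\lambda|^2-\omega_1^2\big|\big)+\tau\big(\log\big||X_2|^2-\omega_2^2\big|\big)-2\log|\omega_1+\omega_2| .
\]
If $\theta_1\theta_2>0$, the $\omega_j$ are purely imaginary, and this is the formula of \cite[Proposition 3.5(3)]{BKZ}. If $\theta_1\theta_2<0$, the same formula is evaluated at a real fixed point of $H_2\circ H_1$.
\end{rem}

\section{Examples}\label{sec:examples}

\begin{example}
\textbf{The single ring.} Take $X_1=0$ in Proposition \ref{prop:ring}. For $\lambda\ne0$, only $y=|\lambda|^2$ contributes, so
\[
Q(\lambda)=\log|\lambda|^2+J_{|X_2|^2}(|\lambda|^2).
\]
The spectral radius of $X_2$ is $m_2(X_2)^{1/2}$ by \cite{HL}, and $\Phi(\lambda)=\log|\lambda|^2$ beyond this radius. For $m_2(X_2)^{1/2}<x<\|X_2\|$, Corollary \ref{cor:radius} gives
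\[
\lim_{N\to\infty}\frac1N\log\PP(\operatorname{spr}(U_N\Sigma_NV_N)\ge x)=-J_{|X_2|^2}(x^2).
\]
\end{example}

\begin{example}
\textbf{A sum of Haar unitaries.} Let $X_N=W_1+\dots+W_n$, where $n\ge2$ and the $W_j$ are Haar unitary. The vectors $W_jv$ are independent and uniform, and their Gram matrix has rate function $-\log\det\Gamma$. By convexity and symmetry, the cheapest way to have $\|X_Nv\|^2=y$ is to make all the off-diagonal entries equal. The direction of $X_Nv$ is uniform and independent of its length, so the proof of Proposition \ref{prop:ring} applies with
\[
J_2(y)=-\log\frac yn-(n-1)\log\frac{n^2-y}{n^2-n},\quad0<y<n^2 .
\]
We obtain
\[
Q(\lambda)=\log n-(n-1)\log\frac{n^2-|\lambda|^2}{n^2-n},\quad0<|\lambda|<n .
\]
In the disk $|\lambda|<\sqrt n$, the function $\frac1{4\pi}\Delta Q$ is the known Brown density $n^2(n-1)/(\pi(n^2-|\lambda|^2)^2)$ of \cite{HL}. For $\sqrt n<x<n$, the probability that the spectral radius exceeds $x$ is $\exp(-NJ_2(x^2)+o(N))$.
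\end{example}

\begin{example}
\textbf{Deformed Ginibre matrices.} Let $X_N=A_N+\sqrt t\,C_N$, where $A_N$ converges strongly to $X_1$. By \eqref{eq:heat} and Lemma \ref{lem:frames},
\[
Q(\lambda)=\sup_{\kappa>-s(X_1-\lambda)^2}\{\tau(\log(|X_1-\lambda|^2+\kappa))-\kappa/t\}.
\]
This differs from the formula \eqref{eq:zhong} for $\Phi$ only in that negative values of $\kappa$ are allowed. For $X_1=0$ and $t=1$, we recover the classical rate $|\lambda|^2-1-\log|\lambda|^2$ outside the unit disk.

Suppose now that $X_1$ is a standard semicircular element. The choice $\kappa=1-s(X_1-\lambda)^2$ shows that
\[
Q(\lambda)\ge(\operatorname{dist}(\lambda,[-2,2])^2-1)/t .
\]
If we replace $A_N$ by a GUE matrix, the limit $X$ does not change. However, \eqref{eq:heat} and a Gaussian integration now give the field
\[
\frac{(\Re\lambda)^2}{2+t}+\frac{(\Im\lambda)^2}t+\log(1+t)-1 .
\]
By Theorem \ref{thm:Q}, both fields equal $\Phi$ on the filled ellipse $\sigma(X)$. They differ for large real $\lambda$. Thus the field depends on the matrix model and not only on $X$. For the deterministic model, analytic continuation of $\Phi$ gives the wrong rate far from the spectrum.
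\end{example}

\end{document}
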